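# Rank Intraclass Correlation and Noise Sensitivity of First-Passage Times in Three and Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Passage times in first-passage percolation are expected to decorrelate when a small fraction of the edge weights is resampled. For point-to-point times on $\mathbb Z^d$ with $d\ge3$, this has remained open. We regard the original and resampled times as two observations from one cluster and study their rank intraclass correlation coefficient (ICC). For two-valued positive weights, with the smaller value subcritical for oriented percolation, we prove that the rank ICC tends to zero at every fixed noise level. So does Fisher's ICC, and the two times become asymptotically independent. In particular, being above the median is noise sensitive. The results hold in every direction and every dimension $d\ge2$, with no assumption on the limit shape.

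## 1 Introduction

First-passage percolation is a basic model of travel through a random medium. Each lattice edge receives an independent weight, and the passage time between two vertices is the least total weight of a path joining them. A function of the weights is noise sensitive if resampling a small fraction of them gives an almost independent outcome (Benjamini et al., 1999). In 2011, Benjamini asked whether the event that a passage time exceeds its median has this property (see Ahlberg and de la Riva, 2023). Ahlberg et al. (2023) conjectured that the passage times themselves decorrelate, and noted that this was unknown even at a fixed noise level.

These questions are hard to approach through moments, because the scale of the fluctuations is unknown. The difficulty is greatest when $d\ge3$. The edges at an endpoint keep the covariance bounded away from zero, so decorrelation requires the variance to diverge. Newman and Piza (1995) proved divergence in the plane, but their method gives only a constant lower bound in higher dimensions (Auffinger et al., 2017).

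Earlier results concern other observables or exactly solvable models. Ahlberg and de la Riva (2023) proved noise sensitivity for crossings of an $n\times n$ square by paths of vertical range at most $n^\alpha$, $\alpha<1/22$. Dembin and Elboim (2025) reached $\alpha<1/2$, and treated unrestricted crossings under an unproved curvature assumption. They remarked that crossings should be easier in higher dimensions, where the influence is shared among many edges; this reasoning does not apply when the endpoints are fixed. Ahlberg et al. (2026) proved noise sensitivity for planar geometric last-passage percolation. Elboim (2024) proved anti-concentration of planar passage times with absolutely continuous weights.

Here we settle the point-to-point problem for two-valued weights in dimensions $d\ge3$. The proof does not depend on the dimension and also covers $d=2$. Our starting point is the rank ICC of Tu et al. (2023), which correlates two members of a cluster after applying their common distribution function. It measures noise sensitivity without reference to the scale of the fluctuations. At the decisive step we also compare passage times through their order, using a median smoother.

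Section 2 defines the model and its two ICCs. Section 3 states the results and outlines the argument. Section 4 gives two applications, and Section 5 discusses limitations. All proofs are in the Supporting Information.

## 2 Population Parameters

### 2.1 Passage Times

Let $d\ge2$. Each edge of $\mathbb Z^d$ is independently *light*, with weight $1$, with probability $p$, or *heavy*, with weight $b>1$, with probability $q=1-p$. Any two distinct positive weights reduce to this case by scaling. Throughout we assume
$$0<p<\vec p_c(d),$$
where $\vec p_c(d)$ is the critical probability of oriented bond percolation.

Write $\omega$ for the weights and $T(y,z)$ for the passage time. A minimizing path is a *geodesic*. We write $|\cdot|$ for the $\ell^1$ norm and $Q(y,r)=y+[-r,r]^d$. Constants $c,C>0$ may change from line to line. Since $|y-z|\le T(y,z)\le b|y-z|$, a geodesic has at most $Cr$ vertices in any cube of side $r$.

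We use one published result on the model. For some $\alpha_0>0$, the probability that some geodesic from $0$ to $x$ has fewer than $\alpha_0|x|$ heavy edges is at most $Ce^{-c|x|}$. This is the main theorem of Jacquet (2023), applied to a single heavy edge. Put $\alpha=\alpha_0/b$, and let $\mathcal G(y,m)$ be the event that every geodesic with $m$ edges starting in $Q(y,2m)$ has at least $\alpha m$ heavy edges. This event is determined by the weights in $Q(y,Cm)$, and a union bound gives
$$P\{\mathcal G(y,m)^c\}\le Ce^{-cm}.\tag{1}$$

### 2.2 Two Hierarchies

Fix $\varepsilon\in(0,1)$. A *cluster* is a random set of edges, each included independently with probability $1-\varepsilon$, together with their weights. A member of the cluster draws the remaining weights independently and reports the passage time from $0$ to $x$. Two members give a pair $(T,T^\varepsilon)$, where $T=T(0,x)$ and $T^\varepsilon$ is its value after each weight is resampled with probability $\varepsilon$.

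Let $F$ be the CDF of $T$, and let $F^*(t)=\{F(t)+F(t-)\}/2$. The rank ICC and Fisher's ICC are
$$\gamma_I(x)=\operatorname{corr}\{F^*(T),F^*(T^\varepsilon)\},\qquad \rho_I(x)=\operatorname{corr}(T,T^\varepsilon).$$

## 3 Asymptotic Properties

### 3.1 Main Result

**Theorem 1.** *Let $d\ge2$, $b>1$, $0<p<\vec p_c(d)$ and $\varepsilon\in(0,1)$. As $|x|\to\infty$, we have $\gamma_I(x)\to0$, $\rho_I(x)\to0$, and*
$$\sup_{s,t}\big|P(T>s,\,T^\varepsilon>t)-P(T>s)P(T>t)\big|\to0.\tag{2}$$

The theorem rests on two propositions. The first lets us smooth $F^*$ on a diverging scale.

**Proposition 1.** *For every $K$, $\sup_tP\{t\le T(0,x)\le t+K\}\to0$ as $|x|\to\infty$.*

For a function $G$ of the weights, let $D_eG$ be its value with $e$ heavy minus its value with $e$ light. Put $\operatorname{Inf}_e(G)=E|D_eG|$.

**Proposition 2.** *Let $|x_n|\to\infty$ and $\lambda_n\to\infty$. Suppose that $0<\varphi_n'\le1/\lambda_n$, that $\log\varphi_n'$ is $(1/\lambda_n)$-Lipschitz, and that $G_n=\varphi_n(T(0,x_n))$ has variance at most $1$. Then $\sum_e\operatorname{Inf}_e(G_n)^2\to0$.*

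### 3.2 Outline of the Proof

Given a geodesic and all weights off it, the weights on it are independent variables conditioned on upper bounds for interval sums. In Web Appendix A we show that the bounds on long intervals are rarely close to binding. Otherwise, raising weights along a segment would multiply probabilities by more than polynomial volume growth allows. This proves Proposition 1.

For Proposition 2, grow metric balls from the two endpoints until they touch. If the squared influences do not vanish, the contact point looks like a typical boundary point of each ball, and also of their Minkowski difference. A typical boundary point of a rough set lies in a large-scale valley half of the time. The contact point cannot lie in a valley of both balls, and a valley of either ball is a valley of the difference. The difference would then have valleys with probability one, a contradiction. Web Appendices B and C make this precise, and Web Appendix D deduces the theorem.

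Several tools are borrowed. Counting raising against lowering moves recalls the ratio argument of Kesten (1963). The martingale bound follows Newman and Piza (1995), and randomizing an endpoint follows Benjamini et al. (2003). Stationary limits of passage-time increments appear in Hoffman (2008) and Damron and Hanson (2014). The smoother is $L^1$ total variation denoising (Chan and Esedoglu, 2005; Ghoshal and Chatterjee, 2026).

##4 Applications

### 4.1 Being Above the Median

Let $m_x$ be a median of $T(0,x)$. Proposition 1 and (2) give
$$P(T>m_x)\to\tfrac12,\qquad P(T>m_x,\,T^\varepsilon>m_x)\to\tfrac14 .$$
Thus being above the median is nondegenerate and noise sensitive in every dimension $d\ge2$. The same holds for any fixed quantile.

### 4.2 Prediction from a Partial Survey

Members of a cluster are conditionally independent, so $\rho_I=\operatorname{var}\{E(T\mid\text{cluster})\}/\operatorname{var}(T)$. Hence a randomly chosen 99% of the weights explains a vanishing share of the variance of $T$. This is the fixed-noise case of the conjecture of Ahlberg et al. (2023), for two-valued weights.

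## 5 Discussion

We proved that the rank ICC of resampled passage times vanishes in every dimension $d\ge2$. We never needed the order of the fluctuations, which enters only through the divergence of a smoothing bandwidth. The same influence bound also handles Fisher's ICC.

The result has limitations. The proof uses compactness and gives no rate, so it does not locate the transition when $\varepsilon$ shrinks with $|x|$. It treats only two-valued weights. Some condition on $p$ is needed, since planar fluctuations stay bounded inside the oriented percolation cone (Zhang, 2008). Continuous weights and quantitative bounds remain for future work.

## References

Ahlberg, D., Deijfen, M., and Sfragara, M. (2023). Chaos, concentration and multiple valleys in first-passage percolation. arXiv:2302.11367.

Ahlberg, D. and de la Riva, D. (2023). Is 'being above the median' a noise sensitive property? arXiv:2308.16388.

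Ahlberg, D., Hillairet, M., and Toropova, E. (2026). Noise sensitivity in last-passage percolation. arXiv:2601.05361.

Auffinger, A., Damron, M., and Hanson, J. (2017). *50 Years of First-Passage Percolation*. American Mathematical Society.

Benjamini, I., Kalai, G., and Schramm, O. (1999). Noise sensitivity of Boolean functions and applications to percolation. *Publ Math IHÉS* **90**, 5–43.

Benjamini, I., Kalai, G., and Schramm, O. (2003). First passage percolation has sublinear distance variance. *Ann Probab* **31**, 1970–1978.

Chan, T. F. and Esedoglu, S. (2005). Aspects of total variation regularized $L^1$ function approximation. *SIAM J Appl Math* **65**, 1817–1837.

Cordero-Erausquin, D. and Ledoux, M. (2012). Hypercontractive measures, Talagrand's inequality, and influences. In *Geometric Aspects of Functional Analysis*. Springer.

Damron, M. and Hanson, J. (2014). Busemann functions and infinite geodesics in two-dimensional first-passage percolation. *Commun Math Phys* **325**, 917–963.

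Dembin, B. and Elboim, D. (2025). Noise sensitivity and variance lower bound for minimal left-right crossing of a square in first-passage percolation. arXiv:2505.03211.

Elboim, D. (2024). Small ball probabilities for the passage time in planar first-passage percolation. arXiv preprint.

Ghoshal, D. and Chatterjee, S. (2026). An exact pointwise characterization for total variation denoising in quantile regression. arXiv:2605.01237.

Hoffman, C. (2008). Geodesics in first passage percolation. *Ann Appl Probab* **18**, 1944–1969.

Jacquet, A. (2023). Geodesics in first-passage percolation cross any pattern. *Electron J Probab* **28**. arXiv:2204.02021.

Kesten, H. (1963). On the number of self-avoiding walks. *J Math Phys* **4**, 960–969.

Newman, C. M. and Piza, M. S. T. (1995). Divergence of shape fluctuations in two dimensions. *Ann Probab* **23**, 977–1005.

O'Donnell, R. (2014). *Analysis of Boolean Functions*. Cambridge University Press.

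Schmidt, K. (1977). *Cocycles on Ergodic Transformation Groups*. Macmillan India.

Tu, S., Li, C., Zeng, D., and Shepherd, B. E. (2023). Rank intraclass correlation for clustered data. arXiv:2303.04880.

Zhang, Y. (2008). Shape fluctuations are different in different directions. *Ann Probab* **36**, 331–362.

# Supporting Information

## Web Appendix A

### A.1 The conditional law along a geodesic

Attach independent uniform marks to the edges, and break ties between paths by the sum of their marks. This selects a unique geodesic between any two vertices. Subpaths of a selected geodesic are selected. A path stays selected when one of its edges is made light, or when an edge off it is made heavy.

Let $\Gamma=(\Gamma_0,\dots,\Gamma_N)$ be the selected geodesic from $0$ to an endpoint $x'$, with time $T$. The endpoint may be random, independently of the weights and marks. Let $z_i$ indicate that the $i$th edge of $\Gamma$ is heavy. The *background* consists of $\Gamma$, the marks, and the weights off $\Gamma$.

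For an interval $J$ of edge indices, a *bypass* joins the endpoints of the subpath $\Gamma_J$ without using an edge of $\Gamma$. The path $\Gamma$ is selected exactly when each $\Gamma_J$ beats all its bypasses. Indeed, we can then replace each excursion of a competing path by a better piece of $\Gamma$. Given the background, the law $\mu$ of $z$ is therefore the Bernoulli$(q)$ product law conditioned on
$$\mathcal K=\Big\{z:\ \sum_{i\in J}z_i\le c_J\ \text{ for all intervals }J\Big\},$$
where $c_J\in\mathbb Z\cup\{\infty\}$ depends only on the background. The *slack* of $J$ is $c_J-\sum_{i\in J}z_i$, and $J$ is *binding* if its slack is zero.

For $j\ge3$ we use the scales
$$\ell=(j!)^9,\qquad m=j^4,\qquad h=\ell/m,\qquad k=\lceil j\log j\log\log j\rceil,$$
adding the subscript $j$ when needed. The intervals $W_j=[h/m,2\ell)$ are disjoint, and
$$k_j/\log\ell_j\to\infty,\qquad k_j^2/m_j\to0,\qquad \sum_j1/k_j=\infty.\tag{3}$$

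Given a sequence of endpoints and functions $\Psi_n(\Gamma,i,t)>0$, define measures on configurations with a distinguished index $i$ by
$$\mathfrak m_n(A)=E\sum_{i=1}^N\Psi_n(\Gamma,i,T)\,1_A .$$
We call $(\Psi_n)$ *admissible* if the following hold.

**(W1)** The masses of $\mathfrak m_n$ are bounded, $\sup\Psi_n\to0$, and $\log\Psi_n$ is $o(1)$-Lipschitz in $(i,t)$.

**(W2)** Let $\mathcal B_j(y)$, $y\in\mathbb Z^d$, be translates of one event, with $\mathcal B_j(y)$ determined by the weights and marks in $Q(y,C\ell_j)$. If $P(\mathcal B_j)$ decays faster than every power of $\ell_j$, then $\lim_j\limsup_n\mathfrak m_n\{\mathcal B_j(\Gamma_i)\}=0$.

**Lemma A1.** *If $x'=x_n$ and $|x_n|\to\infty$, then $\Psi_n=1/N$ is admissible.*

*Proof.* Only (W2) needs proof. Tile $\mathbb Z^d$ by cubes of side $\ell$. Call a cube bad if $\mathcal B_j(y)$ occurs for some $y$ in it. This has probability $\beta_j\to0$, and cubes more than a fixed number of tiles apart are independent.

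The vertices $\Gamma_0,\Gamma_\ell,\dots$ determine a sequence of $g=\lfloor N/\ell\rfloor+1$ cubes, for which there are at most $3^{dg}$ choices. These cubes and their neighbors cover $\Gamma$, and each contains at most $C\ell$ of its vertices. If $\delta N$ vertices lie in bad cubes, at least $c\delta g$ mutually independent cubes among them are bad. The probability of this is at most
$$\sum_{g\ge|x_n|/\ell}3^{dg}\,2^{3^dg}\beta_j^{c\delta g}.$$
For every fixed $\delta>0$ and every large $j$, this tends to zero with $n$. ∎

### A.2 Balance between raising and lowering

Split the indices into consecutive blocks of length $\ell$. By (W1), the last $2\ell$ indices have mass $o(1)$, and we discard them. A light edge of a block $I$ is *free* if, after it is made heavy, all subpaths of $\Gamma_I$ with at most $h$ edges are still selected. Let $R_I$ and $H_I$ count the free and the heavy edges of $I$.

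For $z\in\mathcal K$, whether an edge is free depends only on the weights within distance $Ch$ of it. Hence changing one or two coordinates within $\mathcal K$ changes $R_I$ by at most $Ch$. Below, $I$ is the block of the distinguished index.

**Lemma A2.** *Let $(\Psi_n)$ be admissible and $\delta\in(0,1)$. There is a finite set of integers $j\ge1/\delta$ such that, for each large $n$, one of them satisfies*
$$\int\frac{(qR_I-pH_I)_+}{\ell}\,d\mathfrak m_n\le C\delta,\qquad \mathfrak m_n(H_I<\alpha\ell)\le\delta .$$

*Proof.* Call a block *biased* if $qR_I-pH_I\ge\delta\ell$.

*Step 1: a rare event.* For vertices $u,v$, let $\mathcal A(u,v)$ be the event that:

- their selected geodesic has $\ell$ edges and, viewed as a block with counts $R$ and $H$, is biased;
- at least half of the $R^k$ ordered $k$-tuples of its free edges are *good*.

Here a tuple is good if its edges are distinct and the path stays selected when all of them are made heavy.

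Raising a good tuple multiplies the probability of a configuration by $(q/p)^k$. The result determines the path, which now has $H+k$ heavy edges. It therefore arises from at most $(H+k)^k$ pairs of a configuration and a tuple. Consequently,
$$E\Big[1_{\mathcal A(u,v)}\,\frac12\Big\{\frac{qR}{p(H+k)}\Big\}^k\Big]\le1 .$$
For large $j$ the ratio in braces is at least $1+\delta/2$, so $P\{\mathcal A(u,v)\}\le2(1+\delta/2)^{-k}$.

Let $\mathcal B_j(y)$ be the union of $\mathcal G(y,\ell)^c$ and all $\mathcal A(u,v)$ with $u\in Q(y,2\ell)$. There are at most $C\ell^{2d}$ relevant pairs. By (1) and (3), condition (W2) applies to $\mathcal B_j$.

*Step 2: an exchange chain.* Fix the background and a block $I$, and let $I'$ be the next block. Put
$$\mu_I(z)=\mu(z)\sum_{i\in I}\Psi_n(\Gamma,i,T(z)).$$
Choose $i\in I$ and $i'\in I'$ uniformly. If $i$ is free and $i'$ is heavy, exchange their weights, and kill the chain if the result leaves $\mathcal K$. Otherwise do nothing. Call this kernel $\mathsf Q$ and its killing probability $\chi(z)$. Define $\chi'(z)$ in the same way with the two blocks interchanged, and set
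$$\Delta=(R_IH_{I'}-R_{I'}H_I)/\ell^2 .$$

An exchange preserves $T$ and $\mu_I$. If two elements of $\mathcal K$ differ by an exchange between the blocks, the light edge involved is free in each of them. This holds because raising an edge outside a block keeps that block selected. Thus the surviving exchanges in the two directions are inverse to each other, and
$$\mu_I\mathsf Q-\mu_I=-(\Delta+\chi')\mu_I .$$
For the same reason, every function $g$ satisfies
$$\int g\,(\Delta-\chi+\chi')\,d\mu_I=\int\ell^{-2}\sum_{z^*}\{g(z)-g(z^*)\}\,d\mu_I(z),$$
where $z^*$ runs over the surviving forward exchanges.

Take for $g$ the truncation of $\sqrt m\,\Delta$ to $[-1,1]$. An exchange changes $\Delta$ by at most $C/m$, and $|\Delta|\le g\Delta+m^{-1/2}$. Hence
$$\|\mu_I\mathsf Q-\mu_I\|_1\le C\int(m^{-1/2}+\chi+\chi')\,d\mu_I .\tag{4}$$

*Step 3: killing is rare at some scale.* Let $r_+(i)$ be the largest value of $\max J-i$ over binding intervals $J\ni i$, or $-\infty$ if there is none. Define $r_-(i)$ using $i-\min J$.

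Suppose the proposal $(i,i')$ kills the chain, and let $z^-$ be $z$ with only $i'$ lowered. In $z^-$, some binding interval contains $i$ and none contains $i'$, so $r_+(i)<2\ell$. Since $i$ was free, that interval is longer than $h$, unless $i$ is within $h$ of an end of $I$.

Consider the indices that lie in a binding interval longer than $h$ and have $r_+<h/m$. Suppose two of them satisfy $0<i_2-i_1\le h/2$. Then the interval of $i_2$ contains $i_1$, which forces $i_2-i_1<h/m$. These indices therefore make up at most a fraction $C/m$ of $I$.

Apart from a fraction $C/m$ of the choices of $i$, killing thus requires $r_+(i)\in W_j$ in $z^-$. Also $\mu_I(z)\le C\mu_I(z^-)$. The same argument applies to $\chi'$ with $r_-$. After summing over blocks and averaging over backgrounds, the right side of (4) is at most $C(m^{-1/2}+a_j)$, where
$$a_j=\mathfrak m_n\{r_+(i)\in W_j\}+\mathfrak m_n\{r_-(i)\in W_j\}.$$

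The $W_j$ are disjoint, so $\sum_ja_j\le C$. Since $\sum_j1/k_j=\infty$, for any $j_0$ and $\eta>0$ there is a $j_1$, independent of $n$, such that $k_ja_j\le\eta$ for some $j\in[j_0,j_1]$.

*Step 4: biased blocks would be killed.* Run the chain for $t=\lceil2k/(\alpha\delta)\rceil$ steps. As $\mathsf Q$ is an $L^1$ contraction, the total killed mass is at most $Ct(m^{-1/2}+a_j)$.

Start from a configuration in which $I$ is biased and $\mathcal B_j(\Gamma_i)$ fails. Then $R_I\ge\delta\ell$ and $H_{I'}\ge\alpha\ell$, and more than half of the $k$-tuples are not good. Except with probability $Ct^2/m$, no proposed edge is within distance $Ch$ of an edge proposed at an earlier step. In that case, acceptance is decided by the initial configuration.

Judged by the initial configuration, each proposal is accepted with probability at least $\alpha\delta$, and the accepted edges of $I$ are independent and uniform among its free edges. With probability at least $1/2-o(1)$ as $j\to\infty$, there are $k$ acceptances and the first $k$ form a tuple that is not good. Raising this tuple makes $\Gamma_I$ unselected, and lowering edges of $I'$ cannot repair that. So the chain is killed with probability at least $1/4$. Therefore
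$$\mathfrak m_n(I\text{ is biased})\le\mathfrak m_n\{\mathcal B_j(\Gamma_i)\}+C\delta^{-1}k\,(m^{-1/2}+a_j).$$

Taking $j_0$ large and $\eta$ small makes each term on the right at most $\delta$ for large $n$. This gives the first bound. The second follows because $H_I<\alpha\ell$ implies $\mathcal B_j(\Gamma_i)$. ∎

### A.3 Proof of Proposition 1 and localization of near-geodesics

Fix an integer $t$, take $\delta$ small relative to $1/t$, and use the scale from Lemma A2. Consider the chain that picks a uniform edge of $I$, raises it if it is free, and is killed on leaving $\mathcal K$. By (W1), one step changes $\mu_I$ by
$$\Big\{\frac{pH_I-qR_I}{q\ell}+o(1)\Big\}\mu_I .$$
Mass cannot increase, so the positive part of this change is no larger than its negative part. Lemma A2 now gives
$$\int|pH_I-qR_I|\,\ell^{-1}\,d\mathfrak m_n\le C\delta$$
for large $n$. This has two consequences.

(a) During the first $t$ steps, the evolved measure stays within $Ct\delta$ of $\mathfrak m_n$ in total variation.

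(b) Outside a set of mass $C\delta$, we have $R_I\ge c\ell$. From such a state, each of the first $t$ steps either kills the chain or increases $T$ by $b-1$, with probability at least $c/2$.

*Proof of Proposition 1.* Take $\Psi_n=1/N$, so that the weights have law $P$ under $\mathfrak m_n$. From a state as in (b), the expected number of the first $t$ steps with $T$ in a given interval of length $K$ is at most $C(K+1)$. By (a),
$$t\,\sup_uP(u\le T\le u+K)\le C(K+1)+Ct^2\delta .$$
Let $n\to\infty$, then $\delta\to0$, then $t\to\infty$. ∎

Let $\mathcal U_{K,M}$ be the event that some vertex $y'$ with $|y'-\Gamma_i|>M$ satisfies
$$|T(0,y')-T(0,\Gamma_i)|\le K,\qquad T(0,y')+T(y',x')\le T+K.\tag{5}$$

**Lemma A3.** *For admissible $(\Psi_n)$ and every $K$, $\lim_{M\to\infty}\limsup_n\mathfrak m_n(\mathcal U_{K,M})=0$.*

*Proof.* Call a block *exposed* if it lies in an interval of slack at most $K/(b-1)$. Take $t=\lceil C(K+1)\rceil$. From an exposed state satisfying (b), the chain is killed within $t$ steps with probability at least $1/2$. By (a), exposed blocks have mass at most $C(K+1)\delta$.

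Suppose $\mathcal U_{K,M}$ occurs with $M>K$, so that $y'\notin\Gamma$. Follow geodesics from $0$ to $y'$ and from $y'$ to $x'$. Let $\Gamma_{i_1}$ be the last vertex of $\Gamma$ met before $y'$, and $\Gamma_{i_2}$ the first met after it. Write $t_1,t_2$ for their times from $0$.

By (5), the excursion between them takes time at most $t_2-t_1+K$, and $T(0,\Gamma_i)\in[t_1-K,\,t_2+2K]$. It follows that $M\le2(t_2-t_1)+CK$.

Only finitely many values of $\ell$ are in use. For $M$ large, $(i_1,i_2]$ is therefore longer than $3\ell$, has slack at most $K/(b-1)$, and comes within $2K+1$ of $i$. So an exposed block lies within $C(K+1)$ blocks of $i$. By (W1), such indices have mass at most $C(K+1)^2\delta$, and $\delta$ is arbitrary. ∎

## Web Appendix B

### B.1 A median smoother

Call a sequence $(\xi_j)_{j\in\mathbb Z}$ *rough* if $\{j:|\xi_j|\le K\}$ has density zero for every $K$. Call it *flat* if the upper density of $\{j:|\xi_j|>K\}$ tends to zero as $K\to\infty$. Densities are taken over symmetric intervals.

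**Lemma B1.** *For each integer $r\ge1$ there is a measurable map $S_r$, defined on Lipschitz sequences, with the following properties.*

*(a) It is monotone. It commutes with shifts and reversal of the index, with increasing affine maps, and with $\xi\mapsto\xi\wedge0$. If $\xi+\xi'\ge0$, then $S_r\xi+S_r\xi'\ge0$.*

*(b) If $\xi_0=0$ and $\xi$ has bounded stationary increments, then $P\{(S_r\xi)_0<0\}\le1/2$ and $P\{(S_r\xi)_0>0\}\le1/2$.*

*(c) If in addition $\xi_j/j\to0$ and $\xi$ is rough almost surely, then $|(S_r\xi)_0|\to\infty$ in probability as $r\to\infty$.*

*Proof.* Call $\eta$ a *fit* of $\xi$ if there are $s_j,z_j\in[-1,1]$ with
$$s_j(\eta_j-\xi_j)=|\eta_j-\xi_j|,\quad z_j(\eta_{j+1}-\eta_j)=|\eta_{j+1}-\eta_j|,\quad s_j=r(z_j-z_{j-1}).$$
These are the optimality conditions for the convex energy
$$\mathcal E_\xi(\eta)=\sum_j|\eta_j-\xi_j|+r\sum_j|\eta_{j+1}-\eta_j| .$$
So a fit minimizes $\mathcal E_\xi$ on every finite interval, given its boundary values. If $\eta$ fits $\xi$, then $-\eta$ fits $-\xi$, and $g(\eta)$ fits $g(\xi)$ for every nondecreasing $g$. On every finite interval $J$,
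$$\Big|\sum_{j\in J}s_j\Big|\le2r.\tag{6}$$

We claim that $\eta_0\le u:=\max_{|j|\le2r+1}\xi_j$. Otherwise, let $J$ be the maximal interval around $0$ in this window on which $\eta>u$. Then $s=1$ on $J$. If $J$ reaches an end of the window, (6) fails. If it does not, telescoping gives $\sum_Js_j=-2r$, again a contradiction. The analogous lower bound also holds. Thus $|\eta-\xi|\le D$ for a constant $D$ depending on $r$ and the Lipschitz constant.

Minimize $\mathcal E_\xi$ on $[-N,N]$ with boundary values $\xi+D$, and let $\eta^N$ be a minimizer with the largest sum. If $\eta'$ fits some $\xi'\le\xi$, then $\eta'\le\xi+D$. Convexity of the absolute value gives
$$\mathcal E_\xi(\eta^N\vee\eta')+\mathcal E_{\xi'}(\eta^N\wedge\eta')\le\mathcal E_\xi(\eta^N)+\mathcal E_{\xi'}(\eta').$$
So $\eta^N\vee\eta'$ is also a minimizer, and $\eta'\le\eta^N$. The bound by $D$ applies to $\eta^N$ away from the boundary. A subsequential limit $S_r\xi$ is therefore a fit of $\xi$ that dominates every fit of every $\xi'\le\xi$. It is upper semicontinuous on each class of uniformly Lipschitz sequences, and hence measurable.

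This maximality proves (a). For truncation, $(S_r\xi)\wedge0$ fits $\xi\wedge0$, while monotonicity gives $S_r(\xi\wedge0)\le(S_r\xi)\wedge0$. For the last claim, $-S_r\xi'$ fits $-\xi'\le\xi$. Part (b) follows by taking expectations in (6) over long intervals.

For (c), put $\eta=S_r\xi$. Comparing its energy per site with that of a moving average of $\xi$ of length $L$ gives
$$rE|\eta_1-\eta_0|\le CL+rE|\xi_L|/L .$$
Hence $E|\eta_1-\eta_0|\to0$ as $r\to\infty$. The events $A_j=\{|\eta_j-\xi_j|\le K\}$ have equal probability, so
$$P(A_0)^2\le\frac1{N^2}\sum_{i,j=1}^NP(A_i\cap A_j)\le\frac1{N^2}\sum_{i,j=1}^NP(|\xi_{i-j}|\le2K+1)+NE|\eta_1-\eta_0| .$$
Let $r\to\infty$ and then $N\to\infty$. ∎

### B.2 Three surfaces cannot all be typical

Let $\mathcal X$ be the compact space of $b$-Lipschitz functions $X:\mathbb Z^d\to\mathbb R$ with $X(0)=0$. A measure on $\mathcal X$ is *stationary* if it is invariant under the shifts $X\mapsto X(u+\cdot)-X(u)$. Call $X$ *descending* if, for every $u$ and every integer $r\ge1$, some $u'$ satisfies $|u'-u|\le r+1$ and $X(u')\le X(u)-r$.

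**Lemma B2.** *No probability measure $\nu$ on triples $(X_1,X_2,X_3)\in\mathcal X^3$ has all of the following properties.*

*(i) For $i=1,2$, $X_i$ is descending, and the law of $X_i\wedge0$ is absolutely continuous with respect to that of $X\wedge0$ under a finite stationary measure $\pi_i$ on descending functions.*

*(ii) The law of $X_3$ is absolutely continuous with respect to a finite stationary measure $\pi_3$.*

*(iii) For a constant $C$ and all $u$,*
$$X_1(u)+X_2(u)\ge-C,\quad X_3(u)\wedge0\le X_1(u)/b+C,\quad X_3(-u)\wedge0\le X_2(u)/b+C .$$

*(iv) For every $K$, the set $\{u:|X_1(u)|\le K,\ |X_2(u)|\le K\}$ is almost surely finite.*

*Proof.* Suppose that $\nu$ exists.

*Step 1: a common line.* Under a finite stationary measure, $X(ju)/j$ converges for each $u$ by the ergodic theorem. The Lipschitz bound makes the limit invariant under all shifts. It therefore equals the conditional mean of $X(u)$ given the invariant events, and is additive in $u$. By the Lipschitz bound again,
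$$X(u)=\theta\cdot u+o(|u|)$$
for an invariant vector $\theta$. If $X$ is descending, then $\theta\ne0$, and $\theta$ can be read from $X\wedge0$.

Under $\nu$ we thus have $X_i(u)\wedge0=(\theta_i\cdot u)\wedge0+o(|u|)$, with $\theta_1,\theta_2\ne0$. By (iii), $-\theta_2$ and $\theta_3$ are positive multiples of $\theta_1$. Choose a unit vector $\zeta\perp\theta$ by a measurable rule depending only on $\theta^\perp$, and set
$$\xi(X)_j=X(\lfloor j\zeta\rfloor).$$
All three functions then use the same $\zeta$.

Under a stationary measure, an independent uniform offset $U\in[0,1)^d$ gives a sequence $X(\lfloor U+j\zeta\rfloor)$ with stationary increments and zero slope. It differs from $\xi(X)$ by at most $bd$, and we use it whenever stationarity is needed. Shifting $X$ by $u$ changes $\xi(X)$ by at most $2b|u|$.

*Step 2: the first two sequences are rough.* A sequence with stationary increments and $\xi_0=0$ is almost surely rough or flat (compare Schmidt, 1977). To see this, apply the $\sigma$-finite ergodic theorem to the skew product with Lebesgue measure on $\mathbb R$. It shows that
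$$g(t)=\lim_N\frac1{2N+1}\sum_{|j|\le N}e^{-|t+\xi_j|}$$
exists for almost all $t$, and hence for all $t$. The function $g$ is integrable, and it vanishes either everywhere or nowhere.

In the first case $\xi$ is rough. In the second, the median of the density proportional to $g$ increases by $\xi_j$ under the $j$th shift. Then $\xi_j=Y_j-Y_0$ for a stationary sequence $Y$, so $\xi$ is flat.

Moreover, the invariant event that $\xi_j\to+\infty$ in density is null. Conditionally on it we would still have $P(\xi_j>0)+P(\xi_{-j}>0)\le1$, which is impossible.

For descending $X$ with $X(u)\ge0$, the distance from $u$ to $\{X<0\}$ lies between $X(u)/b$ and $X(u)+2$. So roughness, flatness and divergence to $+\infty$ are determined by $X\wedge0$. By (i), the two facts just proved hold under $\nu$ for $X_1$ and $X_2$.

If $\xi(X_1)$ were flat, (iii) and (iv) would force $\xi(X_2)\to+\infty$ in density. The same holds with the indices interchanged. Hence both sequences are rough almost surely, and we may restrict $\pi_1$ and $\pi_2$ to this invariant event.

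*Step 3: signs.* Put $M_r(X)=(S_r\xi(X))_0$. Let $\nu'$ be any probability measure that is absolutely continuous with respect to a finite stationary measure. By the $L^1$ ergodic theorem, the averages of $\nu'$ over shifts in $Q(0,N)$ converge in total variation to a stationary probability measure. These shifts change $M_r$ by at most $CN$, by Lemma B1(a). Lemma B1(b) therefore gives
$$\lim_{K\to\infty}\sup_r\nu'(M_r<-K)\le\tfrac12,\qquad\lim_{K\to\infty}\sup_r\nu'(M_r>K)\le\tfrac12.\tag{7}$$

For $i=1,2$, choose $\nu'\ll\pi_i$ so that $X\wedge0$ has the law of $X_i\wedge0$. By Lemma B1(c), $|M_r|\to\infty$ in $\nu'$-probability. The event $\{M_r<-K\}$ depends only on $X\wedge0$. The second bound in (7) thus yields
$$\liminf_{r\to\infty}\nu\{M_r(X_i)<-K\}\ge\tfrac12\qquad(i=1,2;\ K>0).$$

By (iii) and Lemma B1(a), these two events are disjoint for large $K$, and each implies $M_r(X_3)\le-K/b+C$. Hence $M_r(X_3)\to-\infty$ in probability. By (ii), this contradicts the first bound in (7). ∎

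## Web Appendix C

We prove Proposition 2. If it fails, then along a subsequence there is a coordinate vector $u_0$ such that, with $e(y)=\{y,y+u_0\}$,
$$\sum_y\operatorname{Inf}_{e(y)}(G_n)^2\ge c.\tag{8}$$
We will construct a measure forbidden by Lemma B2. We usually omit the index $n$.

### C.1 Slowly varying weights

Let $\kappa(v)\propto\exp(-|v|/\sqrt\lambda)$ be a probability distribution on $\mathbb Z^d$. Put
$$G^v=\varphi(T(0,x+v)),\qquad \iota^v(y)=\operatorname{Inf}_{e(y)}(G^v),\qquad w=\kappa*\iota^0 .$$
The functions $G^v$ are increasing, so $\sqrt{pq}\,\iota^v(y)$ is a first-order Fourier coefficient. Moving an endpoint by $v$ changes $G^0$ by at most $b|v|/\lambda$. Bessel's inequality gives
$$\|\iota^v-\iota^0\|_2+\|\iota^0(\cdot+v)-\iota^0\|_2\le C|v|/\lambda .$$
Hence $\|w-\iota^0\|_2\to0$ and $\|w\|_2\le C$. By (8),
$$c\le\sum_{v,y}\kappa(v)w(y)\iota^v(y)\le C.\tag{9}$$
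Also $\sup w\le b/\lambda$, the function $\log w$ is $\lambda^{-1/2}$-Lipschitz, and $\sum_v\kappa(v)\operatorname{var}(G^v)\le C$.

**Lemma C1.** *With endpoint $x'=x+v$, $v\sim\kappa$, the functions $\Psi_n=w(\Gamma_i)\varphi'(t)$ are admissible.*

*Proof.* Fix $v$ and put $V(Q)=\operatorname{var}\{E(G^v\mid\omega_Q)\}$. The Fourier expansion gives
$$\sum_yV(Q(y,r))\le Cr^d\operatorname{var}(G^v).$$
Together with the Cauchy–Schwarz inequality, it also gives
$$E(1_{\mathcal B}D_eG^v)\le C\{V(Q)P(\mathcal B)\}^{1/2}$$
whenever $e\subset Q$ and $\mathcal B$ is determined in $Q$.

If $y\in\Gamma$, follow the longer part of $\Gamma$ from $y$ to its first heavy edge $e$, reached at step $g$. Then $e\subset Q(y,g)$ and $\varphi'(T)\le CD_eG^v$. If $g\ge2$, the event $\mathcal G(y,g-1)$ fails. By (1), the expected number of $y$ for which no such edge exists is at most $C$, uniformly in $x'$. These $y$ contribute $o(1)$ to $\mathfrak m_n$.

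Let $\mathcal B(y)$ be translates of one event, determined in $Q(y,r)$ with $r\ge1$. Apply the Cauchy–Schwarz inequality in $y$ and average over $v$. This gives
$$\mathfrak m_n\{\mathcal B(\Gamma_i)\}\le C\sum_{g\ge1}g^d(r+g)^{d/2}\min\{P(\mathcal B),e^{-cg}\}^{1/2}+o(1)\le Cr^{d/2}P(\mathcal B)^{1/4}+o(1).$$
This proves (W2), and taking $\mathcal B$ to be the whole space bounds the mass. The rest of (W1) follows from the properties of $w$ and $\varphi'$. ∎

### C.2 Translating one ball against the other

Let $\omega^1,\omega^2$ be independent environments with passage times $T^1,T^2$. For an integer $s\ge0$, put
$$B_s=\{y:T^1(0,y)\le s\},\qquad A_s(v)=T^2(x,B_s-v).$$
The function $A_s$ is $b$-Lipschitz.

Let $\omega^{s,v}$ agree with $\omega^1$ on the edges touching $B_s$, and with the translate of $\omega^2$ by $v$ elsewhere. The event $\{B_s=B\}$ is determined by the edges touching $B$. Hence $\omega^{s,v}$ has law $P$, and its ball of radius $s$ is $B_s$. From now on, $T$ refers to this environment unless stated otherwise.

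Suppose $x+v\notin B_s$, and let $o=o_{s,v}$ be the last vertex in $B_s$ of the selected geodesic to $x+v$. A path from $x+v$ stopped on reaching $B_s$ uses $\omega^1$ only on its last edge. Applying this observation to the geodesic and to a path attaining $A_s(v)$ gives
$$\begin{gathered}
s-b<T(0,o)\le s,\qquad |T(0,x+v)-s-A_s(v)|\le2b,\\
T(x+v,o)\le A_s(v)+2b,\qquad T^2(x,o-v)\le A_s(v)+3b.
\end{gathered}\tag{10}$$

Write $T(z,e)$ for the time from $z$ to the nearer endpoint of $e$. To each $(s,v,y)$ associate the functions
$$\begin{aligned}
X_1(u)&=T(0,e(y+u))-T(0,e(y)),\\
X_2(u)&=T(x+v,e(y+u))-T(x+v,e(y)),\\
X_3(u)&=A_s(v+u)-A_s(v).
\end{aligned}$$
Define
$$\nu_n=E\sum_{s,v,y}\kappa(v)w(y)\,D_{e(y)}G^v\;1\{e(y)\text{ is light},\ \lfloor T(0,e(y))\rfloor=s\}\;\delta_{(X_1,X_2,X_3)}.\tag{11}$$

After summing over $s$, the mass of $\nu_n$ is $p$ times the sum in (9). Along a subsequence, $\nu_n$ therefore converges weakly to a nonzero finite measure $\nu$.

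In a nonzero term of (11), the edge $e(y)$ lies on every geodesic to $x+v$. So for given $(s,v)$ there is at most one such $y$, and it satisfies $|y-o|\le2$. Since $D_{e(y)}G^v\le C\varphi'(T(0,x+v))$, the induced measure on the endpoint, environment and edge is at most $C\mathfrak m_n$, with $\mathfrak m_n$ as in Lemma C1. Terms with $y$ within a fixed distance of an endpoint have total mass $o(1)$.

### C.3 Verification of the four properties

*Property (iv).* The event that $|X_1(u)|<K$ and $|X_2(u)|<K$ for some $|u|>M+2$ is open. In (11) it implies $\mathcal U_{2K+C,M}$. Now apply Lemma A3.

*Property (iii).* Since $e(y)$ lies on a geodesic, $X_1+X_2\ge-b$.

Next, suppose $X_1(u)\le-br-3b-1$ for an integer $r\ge0$. Then $r\le|u|$, and every vertex within distance $r$ of $o+u$ belongs to $B_s$. Take an $\omega^2$-geodesic from $x$ to $o-v$ and delete its last $r$ edges. For fixed $u$, this is possible outside a set of mass $o(1)$. The shortened path ends in $B_s-v-u$, so (10) gives $X_3(u)\le3b-r$.

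Finally, suppose $X_2(u)<-8b$. By (10),
$$T(x+v,o+u)\le A_s(v)+X_2(u)+7b<A_s(v)-b .$$
A geodesic between these two points therefore avoids $B_s$, and uses only translated weights from $\omega^2$. Its translate by $-v$ joins $x$ to $B_s-(v-u)$. Hence $X_3(-u)\le X_2(u)+7b$.

These bounds imply the inequalities in (iii). They are closed conditions and pass to $\nu$.

*Property (i).* Let $\pi_{i,n}$ be the sum over $v$ and $y$ of the laws of $X_i$ under $P$, with coefficients $\kappa(v)w(y)^2$. Its mass is bounded. Shifting $X_i$ amounts to shifting $y$, and $\log w$ is $o(1)$-Lipschitz. So every subsequential limit $\pi_i$ is stationary. Following a geodesic toward the source, and using $\sup w\to0$, shows that $X_i$ is descending under both $\pi_i$ and $\nu$.

Explore the environment by Dijkstra's algorithm from the source of $X_i$. That is, visit vertices in order of passage time, and at each visit reveal the unrevealed incident edges one at a time. Let $\mathcal F_e$ be the information available just before $e$ is revealed. Orthogonality of martingale increments gives
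$$pq\sum_eE\big[\{E(D_eG^v\mid\mathcal F_e)\}^2\big]=\operatorname{var}(G^v).$$

The function $X_i\wedge0$ at $y$ is $\mathcal F_{e(y)}$-measurable. For continuous $g\ge0$, conditioning and the Cauchy–Schwarz inequality yield
$$\Big\{\int g(X_i\wedge0)\,d\nu_n\Big\}^2\le C\int g(X\wedge0)^2\,d\pi_{i,n}.$$
This inequality passes to the limit and implies the required absolute continuity.

*Property (ii).* Define
$$Z(s,v)=\kappa(v)\,w(o_{s,v})\,\varphi'(T(0,x+v)),$$
computed in $\omega^{s,v}$, with $Z(s,v)=0$ if $x+v\in B_s$. In a fixed environment, a vertex of the geodesic is its last vertex in the ball of radius $s$ for at most $\lceil b\rceil$ integers $s$. Lemma C1 therefore gives $E\sum_{s,v}Z(s,v)\le C$.

Let $\bar Z(s,v)$ be the average of $Z(s,v')$ over $v'\in Q(v,L)$, and set
$$\pi_{n,L}=E\sum_{s,v}\bar Z(s,v)\,\delta_{A_s(v+\cdot)-A_s(v)} .$$
This measure has mass at most $C$, and a unit shift changes it by at most $C/L$ in total variation.

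Fix $L$, and consider a nonzero term of (11) with $y$ far from $x+v$ compared with $L$. For $v'\in Q(v,L)$ we then have $x+v'\notin B_s$. By (10), the vertex $o'=o_{s,v'}$ satisfies
$$T^2(x,o'-v)\le A_s(v)+CL .$$
Translate a path attaining this time by $v$. It has at most $CL$ edges after first reaching $B_s$, so its time in $\omega^{s,v}$ is at most $A_s(v)+CL$. By (10), $o'$ therefore satisfies (5) in $\omega^{s,v}$ with $K=CL$. Also by (10), the passage times entering $Z(s,v)$ and $Z(s,v')$ differ by at most $CL$.

Outside $\mathcal U_{K,M}$, it follows that $|o'-y|\le M+1$. The functions $\kappa$, $w$ and $\varphi'$ vary slowly. For large $n$, the coefficient of our term in (11) is thus at most $CZ(s,v')$ for every $v'\in Q(v,L)$, where $C$ does not depend on $L$ or $M$. Hence it is at most $C\bar Z(s,v)$.

Let $n\to\infty$ along a subsequence on which $\pi_{n,L}\to\pi_{\infty,L}$ for every $L$, and then let $M\to\infty$. By Lemma A3, the third marginal of $\nu$ is at most $C\pi_{\infty,L}$. A subsequential limit $\pi_3$ of these measures as $L\to\infty$ is finite and stationary, and satisfies the same bound.

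After normalization, $\nu$ contradicts Lemma B2. This proves Proposition 2. ∎

## Web Appendix D

We now prove Theorem 1. We need the criterion of Benjamini et al. (1999) for real-valued functions. Versions of it are known (see Ahlberg et al., 2026), and we include a semigroup proof in the style of Cordero-Erausquin and Ledoux (2012).

Let $\mathsf P_r$ multiply Fourier coefficients of degree $j$ by $r^j$, and take $r^4=1-\varepsilon$. By hypercontractivity, $\|\mathsf P_rg\|_2\le\|g\|_\beta$ for some $\beta=\beta(p,r)\in(1,2)$ (O'Donnell, 2014, Chapter 10). Interpolation gives, for some $\vartheta\in(0,1)$,
$$\|\mathsf P_{r^2}D_eG\|_2\le\|\mathsf P_rD_eG\|_\beta\le\operatorname{Inf}_e(G)^\vartheta\,\|\mathsf P_rD_eG\|_2^{1-\vartheta}.$$
The Fourier expansion gives $\sum_e\|\mathsf P_rD_eG\|_2^2\le C_\varepsilon\operatorname{var}(G)$. Combining these with Hölder's inequality,
$$0\le\operatorname{cov}(G,G^\varepsilon)\le pq\sum_e\|\mathsf P_{r^2}D_eG\|_2^2\le C_\varepsilon\Big\{\sum_e\operatorname{Inf}_e(G)^2\Big\}^\vartheta\operatorname{var}(G)^{1-\vartheta}.\tag{12}$$

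*The rank ICC.* By Proposition 1, we can choose $\lambda\to\infty$ so slowly that $\sup_tP(|T-t|\le\lambda^2)\to0$. Let
$$\varphi(t)=P(T+\lambda Y\le t),$$
where $Y$ is independent of $T$ and has density $e^{-|y|}/2$. Then $\varphi$ satisfies the conditions of Proposition 2, and it differs from both $F$ and $F^*$ by $o(1)$ uniformly. By (12),
$$\operatorname{cov}\{\varphi(T),\varphi(T^\varepsilon)\}\to0.\tag{13}$$
The largest atom of $F$ tends to zero, so $\operatorname{var}\{F^*(T)\}\to1/12$. Hence $\gamma_I\to0$.

*Asymptotic independence.* Let $\Lambda(s,t)=\operatorname{cov}(1\{T>s\},1\{T^\varepsilon>t\})$. Harris's inequality, applied given the set of resampled edges, shows that $\Lambda\ge0$. The covariance in (13) equals $\iint\Lambda\,d\varphi\,d\varphi$, and
$$|\Lambda(s,t)-\Lambda(s',t')|\le|F(s)-F(s')|+|F(t)-F(t')| .$$
If $\Lambda(s,t)\ge\eta$ somewhere and $|x|$ is large, then $\Lambda\ge\eta/2$ on a set of $d\varphi\otimes d\varphi$ measure at least $(\eta/8)^2$. So (13) implies (2).

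*Fisher's ICC.* By Proposition 1, $\lambda=\operatorname{var}(T)^{1/2}\to\infty$. Proposition 2 applies to $\varphi(t)=t/\lambda$, and (12) gives $\rho_I\to0$. ∎
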